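\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks[1]

\newtheorem{lemma}{Lemma}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}

\newcommand{\lge}{\langle}
\newcommand{\rge}{\rangle}
\newcommand{\ax}{\mathcal{A}}
\newcommand{\cx}{\mathcal{C}}
\newcommand{\dx}{\mathcal{D}}
\newcommand{\fx}{\mathcal{F}}
\newcommand{\mx}{\mathcal{M}}
\newcommand{\px}{\mathcal{P}}
\newcommand{\bb}{\mathfrak{B}}
\newcommand{\rz}{\mathbb{R}}
\newcommand{\cz}{\mathbb{C}}
\newcommand{\fz}{\mathbb{F}}
\newcommand{\Ga}{\Gamma}
\newcommand{\Om}{\Omega}
\newcommand{\de}{\delta}
\newcommand{\si}{\sigma}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\|#1\|_{\mathrm{av}}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}
\title[Mixed $q$-Gaussian algebras and free group factors]{Isomorphism and non-isomorphism of mixed $q$-Gaussian algebras with free group factors}
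\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the algebras generated by finitely many mixed $q$-Gaussian variables $X_1,\ldots,X_N$ with parameters $-1<q_{ij}=q_{ji}<1$. If $\sum_{j\le i}q_{ij}^2<1$ for every $i$, in particular if $\max_{i,j}|q_{ij}|<N^{-1/2}$, we show that the $C^*$-algebra is that of a free semicircular system and the von Neumann algebra is $L(\fz_N)$. We also show that a smallness condition cannot be avoided: for every $q\ne0$ and all sufficiently large finite $N$, the $q$-Gaussian von Neumann algebra with $N$ generators is not a free group factor. The first proof integrates a transport equation on the Fock space. The second combines Popa's malleable deformation with a gap in the possible distances between two $q$-Gaussian systems.
\end{abstract}
\maketitle

\section{Introduction}
It is a long-standing question whether the $q$-Gaussian algebras of Bo\.zejko and Speicher \cite{BS91,BKS97} depend on $q\in(-1,1)$. At $q=0$ their generators form a free semicircular system $S_1,\ldots,S_N$, and the von Neumann algebra is the free group factor $L(\fz_N)$; see \cite{VDN92}. Guionnet and Shlyakhtenko \cite{GS14}, building on estimates of Dabrowski \cite{Da14}, proved by free monotone transport that neither the $C^*$-algebra nor the von Neumann algebra changes when $|q|$ is small in terms of $N$. Miyagawa and Speicher \cite{MS23} later constructed conjugate variables for all $q$, but the isomorphism problem for finite $N$ has remained open outside the perturbative range; see the introductions of \cite{AJW26,DY26}. With infinitely many generators the algebras do depend on $q$. Borst, Caspers, Klisse and Wasilewski \cite{BCKW23} and Caspers \cite{Ca23} separated $q\neq0$ from $q=0$, and Ding and Yang \cite{DY26} separated all values of $q$. These arguments detect the failure of the Akemann--Ostrand property, which is a feature of infinite dimension.

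Speicher's mixed $q$-Gaussian variables \cite{Sp93,BS94} are the operators $X_i=l_i+l_i^*$ in the Fock representation of
\[
l_i^*l_j-q_{ij}l_jl_i^*=\de_{i,j},
\]
where $Q=(q_{ij})$ is a real symmetric matrix. We write $\ax_Q$ and $\Ga_Q$ for the unital $C^*$-algebra and the von Neumann algebra that they generate, and $\Ga_q(\rz^N)$ for $\Ga_Q$ when $q_{ij}\equiv q$. Nelson and Zeng \cite{NZ16} found a constant $q_0(N)>0$ such that $\ax_Q\cong C^*(S_1,\ldots,S_N)$ and $\Ga_Q\cong L(\fz_N)$ whenever $\max_{i,j}|q_{ij}|<q_0(N)$. Their power series estimates require $\max_{i,j}|q_{ij}|=O(N^{-2})$. The theorem was extended to infinite arrays with small and rapidly decaying entries in \cite{NZ18}, and to Yang--Baxter twists of small norm by Yang \cite{Ya24}.

In this paper we enlarge the range of the isomorphism, and we show that it does not extend to all $Q$.

\begin{theorem}\label{main}
Let $0<q_*<1$.
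\begin{enumerate}
\item[(i)] Let $N\in\{2,3,\ldots,\infty\}$, and let $Q$ be a symmetric $N\times N$ matrix with entries in $[-q_*,q_*]$ such that
\[
\sum_{j\le i}q_{ij}^2<1\qquad\text{for every }i.
\]
Then there is a trace-preserving isomorphism $\ax_Q\cong C^*(S_1,\ldots,S_N)$, and hence $\Ga_Q\cong L(\fz_N)$.
\item[(ii)] There is a constant $C_*$, depending only on $q_*$, with the following property. Let $N$ be finite and $q_{ij}\equiv q$, where
\[
C_*N^{-1/4}\le|q|\le q_*.
\]
Then $\Ga_q(\rz^N)$ is not isomorphic to $L(\fz_r)$ for any $1<r\le\infty$, and neither is its free product with any tracial von Neumann algebra. Moreover, $\ax_Q\not\cong C^*(S_1,\ldots,S_n)$ for $2\le n\le\infty$.
\end{enumerate}
\end{theorem}

Thus $\Ga_q(\rz^N)$ is a free group factor when $q^2N<1$, while for each $q\ne0$ it is a free group factor for only finitely many $N$. The optimal constant in the theorem of Nelson and Zeng satisfies
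\[
N^{-1/2}\le q_0(N)\le CN^{-1/4}
\]
with an absolute constant $C$. We do not decide what happens between these two orders of magnitude. By recent preprints of OpenAI \cite{OAI26} and Shlyakhtenko \cite{Sh26}, neither $L(\fz_N)$ nor $C^*(S_1,\ldots,S_N)$ depends on $N\geq2$. Our proofs do not use these results.

For (i) we shrink the last row and column of $Q$ to zero and follow the variables along this path. Transport along a path of laws was used for convex potentials in \cite{DGS21}. Here we use no potential. The velocity field is explicit, and we integrate it by energy estimates on the Fock space instead of substituting into power series. For (ii) we show that two suitably embedded $q$-Gaussian systems cannot be at distance exactly $N^{-1/4}$ modulo the obvious symmetries. In a free group factor, the malleable deformation would realize this distance. The argument is in the spirit of Popa's spectral gap rigidity \cite{Po07} and of the overlap gap method of Gamarnik and Sudan \cite{GaS17}.

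\section{The Mixed $q$-Gaussian Algebra}

From now on $N$ is finite unless stated otherwise, and $|q_{ij}|\le q_*<1$. In this section $C$ denotes constants depending only on $q_*$. Inner products are linear in the first variable.

We recall the construction from \cite{BS94}. Let $T(e_i\otimes e_j)=q_{ij}e_j\otimes e_i$, and let $T_k$ be $T$ acting in positions $k,k+1$ of $(\cz^N)^{\otimes n}$. The $T_k$ satisfy the braid relations. Let $P^{(n)}$ be the sum, over all permutations of $n$ letters, of the products of $T_k$'s given by reduced expressions. This operator is strictly positive. Let $H^n$ be $(\cz^N)^{\otimes n}$ with the inner product $\lge\cdot,P^{(n)}\cdot\rge_0$, where $\lge\cdot,\cdot\rge_0$ is the standard inner product and $H^0=\cz\Om$. The Fock space is $\fx_Q=\bigoplus_nH^n$, and $\Pi_n$ is the projection onto $H^n$.

For a word $w=w_1\cdots w_n$ in the letters $1,\ldots,N$, put $e_w=e_{w_1}\otimes\cdots\otimes e_{w_n}$. We denote concatenation by $\xi\cdot\eta$ or $\mu(\xi\otimes\eta)$, and we put $l(\xi)\eta=r(\eta)\xi=\xi\cdot\eta$, $l_i=l(e_i)$ and $r_i=r(e_i)$. The adjoint of $\mu$ is
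\begin{equation}\label{coprod}
\mu^*e_w=\sum_{I\subset\{1,\ldots,n\}}\Big(\prod_{p<p',\ p\notin I,\ p'\in I}q_{w_pw_{p'}}\Big)\,e_{w|I}\otimes e_{w|I^c}.
\end{equation}
In particular $l_i^*e_w=\sum_{p:w_p=i}q_{iw_1}\cdots q_{iw_{p-1}}e_{w\setminus w_p}$. The vacuum state $\tau$ is a faithful trace on $\Ga_Q$, and $x\mapsto x\Om$ identifies $L^2(\Ga_Q)$ with $\fx_Q$. The antiunitary $J:x\Om\mapsto x^*\Om$ reverses words, and right multiplication by $X_i$ is $r_i+r_i^*$. For $\xi\in H^n$, the Wick word $W(\xi)$ is the unique polynomial in $X_1,\ldots,X_N$ with $W(\xi)\Om=\xi$.

The \emph{content} of a word is its multiset of letters. Words with different contents are orthogonal. Fix an orthonormal basis $\bb$ of $\fx_Q$ in which each vector is a combination of words of a single content. For a word $u$, or for $u\in\bb$, put
\[
\Xi_ue_w=\Big(\prod_{p,p'}q_{u_pw_{p'}}\Big)e_w,\qquad q_i(u)=\prod_pq_{iu_p}.
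\]
Both depend only on the content of $u$.

The upper bound in the next lemma, and the lower bound for $n=1$, go back to Bo\.zejko \cite{Bo98,Bo99}; see also \cite{No04}. We need a lower bound which is uniform in both degrees.

\begin{lemma}\label{concat}
The maps $\mu_{n,m}:H^n\otimes H^m\to H^{n+m}$ given by concatenation satisfy $\|\mu_{n,m}\|\le C$ and $\|\mu_{n,m}^{-1}\|\le C$.
\end{lemma}
\begin{proof}
Write $P^{(n+m)}=(P^{(n)}\otimes P^{(m)})R_{n,m}$, where $R_{n,m}$ is the part of \eqref{coprod} with $|I|=n$. On $H^n\otimes H^m$ we have $R_{n,m}=\mu_{n,m}^*\mu_{n,m}$. Hence $\|\mu_{n,m}\|^2$ and $\|\mu_{n,m}^{-1}\|^2$ are the spectral radii of $R_{n,m}$ and $R_{n,m}^{-1}$, and we may bound them using any norm. In the standard norm, $\|R_{n,m}\|_0\le\prod_{k\ge1}(1-q_*^k)^{-1}$. This proves the first assertion, and also that $\|\sum_il_il_i^*\|\le C$.

Next, $R_{1,m}=1+T_1+\cdots+T_1\cdots T_m$. The product $c=T_1\cdots T_m$ satisfies $cT_k=T_{k+1}c$ for $k<m$, which gives Zagier's identity \cite{Za92}
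\[
R_{1,m}(1-c)=(1-T_1c)(R_{1,m-1}\otimes1).
\]
Thus $\|R_{1,m}^{-1}\|_0\le\prod_{k\ge1}(1+q_*^k)(1-q_*^{k+1})^{-1}$. So $\mu_{1,m}^{-1}$ is uniformly bounded, and by applying $J$ we see that $\mu_{m,1}^{-1}$ is as well.

Let $g_n=\sup_m\|\mu_{n,m}^{-1}\|^2$. Associativity of concatenation gives $g_{n+1}\le Cg_n$. It now suffices to show that $g_{n+1}\le(1-Cq_*^n)^{-1}g_n$ for large $n$. On the Hilbert space $\mathcal K=H^1\otimes H^n\otimes H^m$ consider $A=R_{1,n}\otimes1$ and $B=1\otimes R_{n,m}$. The two factorizations of $P^{(1+n+m)}$ give $AR_{n+1,m}=BR_{1,n+m}$. Since $R_{1,k}\zeta=\sum_ie_i\otimes l_i^*\zeta$, we have $R_{1,n+m}=A+E$, where
\[
E(\xi\otimes\eta)=\sum_ie_i\otimes\Xi_i\xi\otimes l_i^*\eta,\qquad\xi\in H^{n+1},\ \eta\in H^m.
\]
As a map from $H^{n+1}\otimes H^m$ to $H^1\otimes H^{n+1}\otimes H^{m-1}$, the operator $E$ has norm at most $Cq_*^n$. Regarding it as an operator on $\mathcal K$ only involves $\mu_{1,n}$, $\mu_{n,1}^{-1}$ and $\mu_{1,m-1}$, so the same bound holds there. Finally,
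\[
AR_{n+1,m}A^{-1}=B(1+EA^{-1}),\qquad\|A^{-1}\|\le C,\qquad\|B^{-1}\|\le g_n,
\]
and the desired inequality follows.
\end{proof}

We use the standard product formula for Wick words; see \cite{Kr00}, and \cite{EP03} for constant $q$. It expresses $W(e_{w^1})\cdots W(e_{w^k})\Om$ as a sum over the partial pairings of the word $w^1\cdots w^k$ whose chords join equal letters from different blocks. A pairing contributes the tensor of its unpaired letters. Its weight has a factor $q_{ij}$ for each crossing of an $i$-chord with a $j$-chord, and a factor $q_{ij}$ for each unpaired $j$ lying under an $i$-chord. In particular, $\tau(X_{w_1}\cdots X_{w_n})$ is the sum of the weights of the complete pairings of $w$.

For three blocks, we group the chords by the two blocks that they join. In view of \eqref{coprod}, this gives
\begin{equation}\label{triple}
W(\xi)W(v)W(\eta)\Om=\sum_{x,y,u\in\bb}\big(r(u\cdot x)^*\xi\big)\cdot\big(\Xi_u\,l(Jx)^*r(y)^*v\big)\cdot\big(l(Jy\cdot Ju)^*\eta\big).
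\end{equation}
Here $x$ accounts for the chords from $\xi$ to $v$, $y$ for those from $v$ to $\eta$, and $u$ for those from $\xi$ to $\eta$.

Fix $v\in H^d$. Let $M_{c,c',j}(v)$ be the part of \eqref{triple} in which $x,y,u$ have degrees $c,c',j$, viewed as a linear function of $\xi\otimes\eta\in H^n\otimes H^m$. It takes values in degree $n+m+d-2(c+c'+j)$, and
\begin{equation}\label{Mbound}
\|M_{c,c',j}(v)\|\le C\,N^{j/2}\,q_*^{\,j(d-c-c')}\,\|v\|.
\end{equation}
Indeed, $M_{c,c',j}(v)$ is the composition of the following maps.
\begin{itemize}
\item Adjoints of concatenations, which split $\xi$ and $\eta$ into three parts each.
\item The map $H^c\otimes H^{c'}\to H^{d-c-c'}$ defined by $v$. Its Hilbert--Schmidt norm is at most $C\|v\|$.
\item The pairing $H^j\otimes H^j\to\cz$, weighted by $\Xi_u$. For each content of the middle factor, it has norm at most $N^{j/2}q_*^{j(d-c-c')}$.
\item Concatenation of the three remaining factors.
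\end{itemize}
Taking $\xi=\Om$, so that $c=j=0$, we recover the Haagerup type inequality of \cite{Bo99,No04}:
\begin{equation}\label{haag}
\|W(v)\|\le C(d+1)\|v\|,\qquad v\in H^d.
\end{equation}

\section{The Derivation $\partial$ and the Vector Field $V_t$}

Throughout this section we assume that
\[
\kappa:=\sum_{j=1}^Nq_{Nj}^2<1.
\]
For $t\in[0,1]$, let $Q(t)$ be obtained from $Q$ by replacing $q_{Nj}=q_{jN}$ with $tq_{Nj}$ for $j=1,\ldots,N$. The objects of the previous section now refer to $Q(t)$, and we write $\tau_t$ for the trace. Constants may depend on $Q$ but not on $t$.

Let $\px=\cz\lge Y_1,\ldots,Y_N\rge$. For a monomial $P$, the free difference quotient and the cyclic derivative in the last variable are
\[
\partial P=\sum_{P=AY_NB}A\otimes B,\qquad DP=\sum_{P=AY_NB}BA.
\]
We put $(A\otimes B)\#x=AxB$. For each $t$, the map $P\mapsto P(X_1,\ldots,X_N)\Om$ identifies the polynomials of degree at most $n$ with $H^0\oplus\cdots\oplus H^n$. In this way $\partial$ acts on tensors.

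The fast decay in the following lemma was discovered by Miyagawa and Speicher \cite{MS23} for constant $q$, and extended to twists in \cite{Ya24}. We need bounds which are uniform in $n$.

\begin{lemma}\label{deriv}
On $H^n$ we have $\partial=\sum_{p=1}^n\sum_{k\ge0}\partial_{p,k}$, where $\partial_{p,k}$ maps $H^n$ to $H^{p-1-k}\otimes H^{n-p-k}$ and
\[
\|\partial_{p,k}\|\le CN^{k/2}q_*^{k(k-1)/2}.
\]
\end{lemma}
\begin{proof}
Adjoin a letter $N+1$ by duplicating the last row and column of $Q(t)$. For a word $w$ not containing $N+1$, let $\mathfrak d e_w$ be the sum of all tensors obtained by replacing one letter $N$ with $N+1$. On such words $\mathfrak d$ commutes with $l_1^*,\ldots,l_N^*$, and so $\mathfrak dX_j=X_j\mathfrak d+\de_{j,N}X_{N+1}$. By induction, $\mathfrak d(P\Om)=(\partial P\#X_{N+1})\Om$. Applying \eqref{triple} with $v=e_{N+1}$, we obtain
\[
\cx\,\partial=\sum_{p=1}^n\Delta_p\quad\text{on }H^n,\qquad\text{where}\quad\cx=\sum_{u\in\bb}q_N(u)\,r(u)^*\otimes l(Ju)^*
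\]
and $\Delta_pe_w=\de_{w_p,N}\,e_{w_1\cdots w_{p-1}}\otimes e_{w_{p+1}\cdots w_n}$. Lemma \ref{concat} gives $\|\Delta_p\|\le C$.

To invert $\cx$, define a linear map $\si$ and an operator $\dx$ by
\[
\si e_{w_1\cdots w_k}=(-1)^k\Big(\prod_{p<p'}q_{w_pw_{p'}}\Big)e_{w_k\cdots w_1},\qquad\dx=\sum_{u\in\bb}q_N(u)\,r(u)^*\otimes l(J\si u)^*,
\]
where the parameters are those of $Q(t)$. We have $\mu(1\otimes\si)\mu^*e_w=0$ for every nonempty word $w$. Indeed, in \eqref{coprod} the contributions of two sets $I$ which differ only in the last position cancel. Expanding $u\cdot u'$ in the basis $\bb$, we therefore get
\begin{align*}
\cx\dx&=\sum_{u,u'\in\bb}q_N(u)q_N(u')\,r(u\cdot u')^*\otimes l\big(J(u\cdot\si u')\big)^*\\
&=\sum_{z\in\bb}q_N(z)\,r(z)^*\otimes l\big(J\mu(1\otimes\si)\mu^*z\big)^*=1.
\end{align*}
Both operators preserve the finite-dimensional spaces of bounded total degree, so $\dx=\cx^{-1}$.

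Let $\dx_k$ be the part of $\dx$ with $u\in H^k$. Reversal of words is unitary, so $\|\si|_{H^k}\|\le q_*^{k(k-1)/2}$. On each $H^a\otimes H^b$, the operator $\dx_k$ is $\mu_{a-k,k}^*\otimes\mu_{k,b-k}^*$ followed by a functional on the two middle factors. The norm of this functional is at most $N^{k/2}q_*^{k(k-1)/2}$. Now put $\partial_{p,k}=\dx_k\Delta_p$.
\end{proof}

\begin{prop}\label{field}
There is $\rho\in(0,1)$ such that for every $t$ there are $v_d\in H^d$ with $\|v_d\|\le C\rho^d$ for which $V_t=\sum_dW(v_d)\in\ax_{Q(t)}$ is self-adjoint and satisfies
\begin{equation}\label{cont}
\frac d{dt}\tau_t(P)=\tau_t(\partial P\#V_t),\qquad P\in\px.
\end{equation}
Moreover, $\tau_t(PV_t)$ is a polynomial in $t$ for each $P\in\px$.
\end{prop}
\begin{proof}
Put $\theta_j=q_{Nj}$ for $j<N$ and $\theta_N=q_{NN}/2$. Define
\[
\theta(w)=\sum_p\theta_{w_p}\prod_{p'\ne p}(tq_{Nw_{p'}}),\qquad\Theta e_w=\theta(w)e_w,\qquad\beta_t(A\otimes B)=\lge\Theta A\Om,B^*\Om\rge.
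\]
Suppose that $A$ and $B$ are monomials. By the product formula, $\beta_t(A\otimes B)$ is the sum of the weights of the complete pairings of $BA$, each multiplied by $\theta(w)$, where $w$ lists the chords joining $A$ to $B$. In particular, $\beta_t$ is symmetric and polynomial in $t$.

Now write a monomial $P$ around a circle. Differentiating the weight of a pairing of $P$ amounts to selecting a crossing which involves an $N$-chord. We count these crossings by first selecting the $N$-chord. This counts crossings of two $N$-chords twice, which is compensated by the definition of $\theta_N$. The selected chord cuts the rest of $P$ into two arcs $A$ and $B$, and the sum over all pairings containing it is $\beta_t(A\otimes B)$. Since $\partial DP$ is the sum of $A\otimes B$ over the ordered pairs of distinct occurrences of $Y_N$, we conclude that
\begin{equation}\label{moment}
\frac d{dt}\tau_t(P)=\tfrac12\beta_t(\partial DP).
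\end{equation}

Define $v_d\in H^d$ by $\lge\xi,Jv_d\rge=\frac12\beta_t(\partial\xi)$ for $\xi\in H^d$. Since $\beta_t(\partial P^*)=\overline{\beta_t(\partial P)}$, we have $Jv_d=v_d$. The functional $\beta_t$ vanishes on $H^a\otimes H^b$ for $a\ne b$. On $H^a\otimes H^a$ its norm is the Hilbert--Schmidt norm of $\Theta|_{H^a}$, namely
\[
\Big(\sum_{|w|=a}\theta(w)^2\Big)^{1/2}\le a\Big(\sum_{|w|=a}\prod_pq_{Nw_p}^2\Big)^{1/2}=a\kappa^{a/2}.
\]
Hence Lemma \ref{deriv} gives
\[
\|v_d\|\le C\sum_{2a+2k+1=d}a\,\kappa^{a/2}N^{k/2}q_*^{k(k-1)/2}\le C\rho^d
\]
for any fixed $\rho\in(\kappa^{1/4},1)$. By \eqref{haag}, the series for $V_t$ converges in norm. By construction $\tau_t(PV_t)=\frac12\beta_t(\partial P)$, which proves the last assertion. Finally, \eqref{cont} follows from \eqref{moment}, because $\tau_t(\partial P\#V_t)=\tau_t((DP)V_t)$.
\end{proof}

Let $\de_t:\px\to\ax_{Q(t)}$ be the $*$-derivation $\de_tP=\partial P\#V_t$. It turns out that only the part of $\de_t$ which raises degrees has to be estimated.

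\begin{lemma}\label{raise}
There is $\rho_1<1$ such that $\|\Pi_b\de_t\Pi_a\|\le Ca\rho_1^{\,b-a}$ whenever $b>a$.
\end{lemma}
\begin{proof}
The operator $\Pi_b\de_t\Pi_a$ is the sum of the operators $M_{c,c',j}(v_d)\partial_{p,k}$ over $1\le p\le a$ and over all indices with
\[
b=a-1-2k+d-2(c+c'+j).
\]
As $b>a$, this relation forces $d>b-a$ and $d-c-c'>2j$. So \eqref{Mbound} gives
\[
\|M_{c,c',j}(v_d)\|\le CN^{j/2}q_*^{2j^2}\|v_d\|\le C\rho^d.
\]
The index $j$ is determined by the others, there are at most $(d+1)^2$ choices of $(c,c')$, and $\sum_k\|\partial_{p,k}\|\le C$. Therefore $\|\Pi_b\de_t\Pi_a\|\le Ca\sum_{d>b-a}(d+1)^2\rho^d$, and any $\rho_1\in(\rho,1)$ will do.
\end{proof}

\section{The Averaging Operators $\Phi_{X,X'}$}

In this section $q_{ij}\equiv q$ with $|q|\le q_*$, and
\[
\eps=N^{-1/4}.
\]
Constants again depend only on $q_*$; in particular, they do not depend on $N$.

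Let $(\mx,\tau)$ be a tracial von Neumann algebra. For an $N$-tuple $\xi$ in $L^2(\mx)$, put $\av\xi^2=\frac1N\sum_i\|\xi_i\|_2^2$. Operators and products are applied to tuples entrywise. For a real $N\times N$ matrix $G$ we write $(G\xi)_i=\sum_kG_{ik}\xi_k$.

We call an $N$-tuple $X$ in $\mx$ \emph{admissible} if it has the joint distribution of the $q$-Gaussian variables, and the $W^*(X)$-bimodule $L^2(\mx)\ominus L^2(W^*(X))$ is contained in a multiple of the coarse bimodule. Admissibility is preserved by trace-preserving automorphisms of $\mx$, and by $X\mapsto OX$ for $O\in O(N)$. For admissible $X$, let $\Pi_n^X$ be the projection of $L^2(\mx)$ onto the Wick words of degree $n$ in $X$. For admissible $X$ and $X'$ define operators on $L^2(\mx)$ by
\[
\Xi_X=\sum_{n\ge0}q^n\Pi_n^X,\qquad\Phi_{X,X'}(a)=\frac1N\sum_{j=1}^NX_jaX_j'.
\]
The approximation of $\Xi_X$ by $\Phi_{X,X}$ is well known; cf.\ \cite{BKS97,BCKW23,DY26}. Part (iii) below is a form of the $q$-commutation relation which holds in operator norm, and hence in every bimodule.

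\begin{lemma}\label{average}
Let $X$ and $X'$ be admissible, and put $\Phi=\Phi_{X,X'}$.
\begin{enumerate}
\item[(i)] $\|\frac1N\sum_jX_j^2-1\|\le C\eps^2$. In particular, $\|\Phi\|\le C$.
\item[(ii)] $\|\frac1N\sum_jX_j\otimes(X_j')^{op}\|_{\min}\le C\eps^2$ and $\|\Phi_{X,X}-\Xi_X\|\le C\eps^2$.
\item[(iii)] For $a\in L^2(\mx)$,
\[
\av{\Phi(Xa)-qX\Phi(a)}+\av{\Phi(aX')-q\Phi(a)X'}\le C\eps^2\|a\|_2.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
We compute on the Fock space. By Lemma \ref{concat}, the rows $(l_1,\ldots,l_N)$ and $(r_1,\ldots,r_N)$ have norm at most $C$. The corresponding columns have norm at most $C\sqrt N$. We bound each sum below by writing it as a row times a column. First,
\[
\sum_jX_j^2=N+\sum_j\big(l_jl_j+l_j^*l_j^*+(1+q)l_jl_j^*\big),
\]
which gives (i). In the same way, $\|\sum_jl_j\otimes z_j\|\le C\|\sum_jz_j^2\|^{1/2}$ for self-adjoint $z_j$. This gives the first inequality in (ii), and thus the second one on $L^2(\mx)\ominus L^2(W^*(X))$. On $L^2(W^*(X))$ we have $l_j^*r_j=r_jl_j^*+\Xi_X$, so that
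\[
N(\Phi_{X,X}-\Xi_X)=\sum_j\big(l_jr_j+l_jr_j^*+r_jl_j^*+l_j^*r_j^*\big)
\]
has norm at most $C\sqrt N$.

For (iii), consider the operator matrix $B$ with entries
\begin{align*}
B_{ij}&=X_jX_i-qX_iX_j\\
&=l_jl_i-ql_il_j+(1-q^2)l_jl_i^*+(1-q)\de_{i,j}+l_j^*l_i^*-ql_i^*l_j^*.
\end{align*}
We claim that $\|B\|\le C\sqrt N$. For vectors $\xi_j\in\fx_Q$, the row bound gives
\begin{align*}
\sum_i\Big\|\sum_jl_jl_i\xi_j\Big\|^2&\le C\sum_{i,j}\|l_i\xi_j\|^2\le CN\sum_j\|\xi_j\|^2,\\
\sum_i\Big\|l_i\sum_jl_j\xi_j\Big\|^2&\le CN\sum_j\|\xi_j\|^2,\\
\sum_i\Big\|\sum_jl_jl_i^*\xi_j\Big\|^2&\le C\sum_{i,j}\|l_i^*\xi_j\|^2\le C\sum_j\|\xi_j\|^2.
\end{align*}
The matrices $(l_j^*l_i^*)_{i,j}$ and $(l_i^*l_j^*)_{i,j}$ are the adjoints of the first two matrices above. This proves the claim. Since $B\in M_N(W^*(X))$, the same bound holds for its action on $L^2(\mx)^N$. Now
\[
\Phi(X_ia)-qX_i\Phi(a)=\frac1N\sum_jB_{ij}\,aX_j',
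\]
and $\av{aX'}\le C\|a\|_2$. This bounds the first term in (iii). For the second, take adjoints and exchange $X$ and $X'$.
\end{proof}

We will twice use the following form of the Cauchy--Schwarz inequality. If $a,b,x,y\in\mx$ with $x$ and $y$ self-adjoint, then
\begin{equation}\label{cs}
|\tau(b^*xay)|\le\tau(|b^*|x|a^*|x)^{1/2}\,\tau(|b|y|a|y)^{1/2}.
\end{equation}
To see this, write $a=|a^*|^{1/2}u|a|^{1/2}$ and $b=|b^*|^{1/2}v|b|^{1/2}$ with unitaries $u,v$. The left-hand side is then the modulus of the trace of the product of $v^*|b^*|^{1/2}x|a^*|^{1/2}u$ and $|a|^{1/2}y|b|^{1/2}$.

The point of the next lemma is that closeness of tuples in $L^2$ yields closeness of the averaging operators in operator norm.

\begin{lemma}\label{perturb}
If $X$ and $X'$ are admissible, then
\[
\|\Phi_{X,X'}-\Xi_X\|\le C\big(\av{X'-X}+\eps\big).
\]
\end{lemma}
\begin{proof}
By \eqref{haag} and duality, $\|\Pi_n^Xa\|_2\le C(n+1)\|a\|_1$. Therefore $|\lge\Xi_Xa,b\rge|\le C\|a\|_1\|b\|_1$. Lemma \ref{average}(ii) now shows that
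\begin{equation}\label{small}
|\lge\Phi a,b\rge|\le C\big(\|a\|_1\|b\|_1+\eps^2\|a\|_2\|b\|_2\big),\qquad a,b\in\mx,
\end{equation}
for $\Phi=\Phi_{X,X}$ and for $\Phi=\Phi_{X',X'}$. Averaging \eqref{cs} over $(x,y)=(X_j,X_j')$ gives
\[
|\lge\Phi_{X,X'}a,b\rge|\le\lge\Phi_{X,X}|a^*|,|b^*|\rge^{1/2}\lge\Phi_{X',X'}|a|,|b|\rge^{1/2}.
\]
So \eqref{small} also holds for $\Phi=\Phi_{X,X'}$.

Let $a,b\in\mx$ with $\|a\|_2,\|b\|_2\le1$. Put $a_1=a1_{[0,1/\eps]}(|a|)$ and $a_2=a-a_1$. Then $\|a_1\|\le1/\eps$ and $\|a_2\|_1\le\eps$. Split $b=b_1+b_2$ in the same way. By \eqref{small}, the terms of $\lge(\Phi_{X,X'}-\Phi_{X,X})a,b\rge$ which involve $a_2$ or $b_2$ are at most $C\eps$ in modulus. For the remaining term we have
\begin{align*}
\Big|\frac1N\sum_j\tau\big(b_1^*X_ja_1(X_j'-X_j)\big)\Big|&\le\av{X'-X}\,\av{b_1^*Xa_1}\\
&=\av{X'-X}\,\lge\Phi_{X,X}(a_1a_1^*),b_1b_1^*\rge^{1/2}.
\end{align*}
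The elements $a_1a_1^*$ and $b_1b_1^*$ have $L^1$-norm at most $1$ and $L^2$-norm at most $1/\eps$. So the last factor is at most $C$ by \eqref{small}. We conclude with Lemma \ref{average}(ii).
\end{proof}

\section{Proof of the Main Theorem}

We first integrate the vector field of Section 3.

\begin{prop}\label{transport}
Suppose that $\sum_{j=1}^Nq_{Nj}^2<1$. Then there is a trace-preserving $*$-isomorphism $\alpha:\ax_{Q(0)}\to\ax_Q$ which maps $X_j$ to $X_j$ for every $j<N$.
\end{prop}
\begin{proof}
Let $f=f(t)$ be a $C^1$ path of polynomials of bounded degree. Put $\nabla f=\dot f+\de_tf\in\ax_{Q(t)}$, where polynomials are evaluated at the generators of $\ax_{Q(t)}$. Then $\nabla$ is a $*$-derivation, and \eqref{cont} gives
\begin{equation}\label{metric}
\frac d{dt}\tau_t(f)=\tau_t(\nabla f),\qquad\frac d{dt}\lge f,g\rge=\lge\nabla f,g\rge+\lge f,\nabla g\rge.
\end{equation}
All inner products, norms and projections in this proof are taken at time $t$. The Gram matrix of the monomials of degree at most $n$ is invertible and polynomial in $t$. Hence the projections $\Pi_{\le n}$, viewed as maps on polynomials, depend smoothly on $t$.

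Given $P\in\px$ and $R\ge\deg P$, let $f=P^{R}$ be the path of polynomials of degree at most $R$ which solves
\begin{equation}\label{ode}
\dot f=-\Pi_{\le R}\,\de_tf,\qquad f(0)=P.
\end{equation}
This is a linear equation in a finite-dimensional space. Its coefficients are continuous by the last assertion of Proposition \ref{field}. Note that $\nabla f=\Pi_{>R}\de_tf$. Write $f_n=\Pi_nf$.

\emph{Step 1: estimates independent of $R$.} Fix $n\le R$, and put $g=\Pi_{\le n}f$ and $h=f-g$. We have $\lge\nabla f,g\rge=\lge h,g\rge=\lge h,\dot g\rge=0$. So \eqref{metric} gives
\[
\lge\nabla g,g\rge=-\lge\nabla h,g\rge=\lge h,\nabla g\rge=\lge h,\de_tg\rge,
\]
and hence
\[
\frac d{dt}\|\Pi_{\le n}f\|_2^2=2\re\sum_{a\le n<b\le R}\lge f_b,\de_tf_a\rge.
\]
For $s\ge2$ put $E_s=\sum_n(n+1)^s\|f_n\|_2^2$. Summation by parts yields
\[
\dot E_s=-2\re\sum_{a<b\le R}\big((b+1)^s-(a+1)^s\big)\lge f_b,\de_tf_a\rge.
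\]
Since $b+1\le(a+1)(b-a+1)$, we have
\[
a\big((b+1)^s-(a+1)^s\big)\le s\,(b-a+1)^{s/2}(a+1)^{s/2}(b+1)^{s/2}.
\]
Lemma \ref{raise} and the Cauchy--Schwarz inequality now give $|\dot E_s|\le C_sE_s$, with $C_s$ independent of $R$. Thus each $E_s$ is bounded uniformly in $t$ and $R$. By \eqref{haag}, so is the operator norm $\|f\|\le CE_4^{1/2}$. Using Lemma \ref{raise} once more, we get
\begin{equation}\label{residual}
\|\nabla P^R\|_2\le C\sum_{a\le R}a\,\rho_1^{R-a}\|f_a\|_2\le CE_4^{1/2}\sum_{a\le R}\frac{\rho_1^{R-a}}{a+1}\longrightarrow0
\end{equation}
as $R\to\infty$, uniformly in $t$.

\emph{Step 2: the limit.} By \eqref{metric},
\[
\|P^R(1)-P^{R'}(1)\|_2\le\int_0^1\|\nabla P^R-\nabla P^{R'}\|_2\,dt.
\]
So $P^R(1)$ converges in $L^2$. The bound on $E_8$ improves this to convergence in the norm $E_4^{1/2}$, and hence in operator norm. Call the limit $\alpha(P)\in\ax_Q$. The map $\alpha$ is linear, unital and $*$-preserving. It fixes the variables with $j<N$, because $\de_tY_j=0$.

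Let $P_1,\ldots,P_k\in\px$. The Leibniz rule, \eqref{residual} and the operator norm bound show that $\frac d{dt}\tau_t(P_1^R\cdots P_k^R)\to0$ uniformly in $t$. Hence
\[
\tau_1\big(\alpha(P_1)\cdots\alpha(P_k)\big)=\tau_0(P_1\cdots P_k).
\]
Expanding the square, we find that $\|\alpha(P_1P_2)-\alpha(P_1)\alpha(P_2)\|_2^2=0$. Thus $\alpha$ is a trace-preserving $*$-homomorphism. Since both traces are faithful, it extends to an isometric $*$-homomorphism $\ax_{Q(0)}\to\ax_Q$.

\emph{Step 3: surjectivity.} Solving \eqref{ode} backwards from $t=1$ gives in the same way a trace-preserving $*$-homomorphism $\alpha':\ax_Q\to\ax_{Q(0)}$. By \eqref{metric}, the inner product of two solutions of the differential equation with the same $R$ is constant in $t$. Hence the isometries induced by $\alpha$ and $\alpha'$ on the $L^2$-spaces are adjoint to each other. It follows that they are mutually inverse, and so are $\alpha$ and $\alpha'$.
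\end{proof}

We now return to the setting of Section 4. For admissible tuples $X,X'$ in $\mx$, define
\[
d(X,X')=\inf\big\{\av{uX'u^*-OX}:u\in\mx\text{ unitary},\ O\in O(N)\big\}.
\]

\begin{prop}\label{gap}
There is $C_*$, depending only on $q_*$, such that if $C_*\eps\le|q|\le q_*$, then no two admissible tuples satisfy $d(X,X')=\eps$.
\end{prop}
\begin{proof}
Suppose that $d(X,X')=\eps$. Replacing $X$ and $X'$ by $OX$ and $uX'u^*$ does not change $d$. So we may assume that $Y=X'-X$ satisfies $\av Y\le2\eps$. Write $\Phi=\Phi_{X,X'}$, $\Xi=\Xi_X$ and $\Pi_1=\Pi_1^X$.

Let $k\ge1$ be an integer, which will be chosen below and will be bounded in terms of $q_*$. Constants $C_k$ may depend on $k$, while constants $C$ do not. Since $\eps\le1/C_*$, we may assume that $\eps$ is small in terms of $q_*$ and $k$.

\emph{Step 1: an approximate intertwiner.} Put $a=\Phi^k(1)\in\mx$. By Lemma \ref{perturb},
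\begin{equation}\label{power}
\|\Phi^k-\Xi^k\|\le C_k\eps,\qquad\text{and so}\qquad\|a-1\|_2\le C_k\eps.
\end{equation}
We compute $\Phi^k(Y)$ in two ways. Applying Lemma \ref{average}(iii) $k$ times to $Y=1X'-X1$, we get
\[
\av{\Phi^k(Y)-q^k(aX'-Xa)}\le C_k\eps^2.
\]
On the other hand, $\tau(Y_i)=0$, so $\av{\Xi^kY-q^k\Pi_1Y}\le2|q|^{2k}\eps$. Together with \eqref{power}, this gives
\[
\av{\Phi^k(Y)-q^k\Pi_1Y}\le2|q|^{2k}\eps+C_k\eps^2.
\]
Let $Z=\Pi_1X'=X+\Pi_1Y$. Then
\[
aX'-Za=(aX'-Xa-\Pi_1Y)-(\Pi_1Y)(a-1).
\]
By \eqref{haag}, $\|\Pi_1Y_i\|\le C\|Y_i\|_2$. So the last term has norm at most $C_k\eps^2$, and
\begin{equation}\label{inter}
\av{aX'-Za}\le\gamma:=2|q|^k\eps+C_k|q|^{-k}\eps^2.
\end{equation}
Both $X$ and $X'$ are orthonormal and self-adjoint, so $Z$ is obtained from $X$ by a real contraction. In particular, $Z$ is self-adjoint and $\sum_iZ_i^2\le\sum_iX_i^2\le CN$.

\emph{Step 2: replacing $a$ by a unitary.} For self-adjoint $x$ and $z$, \eqref{cs} gives
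\[
2\tau(a^*zax)\le\tau(|a^*|z|a^*|z)+\tau(|a|x|a|x).
\]
Expanding the squares, we obtain the following inequality (cf.\ \cite{AY81}):
\[
\|[x,|a|]\|_2^2+\|[z,|a^*|]\|_2^2\le2\|ax-za\|_2^2.
\]
Write $a=u|a|$ with $u$ unitary, and $|a|=\lambda+h$ with $\lambda=\tau(|a|)$. By \eqref{power}, $\lambda\ge|\tau(a)|\ge1/2$. The operator $\Xi_{X'}$ has norm at most $q_*$ on elements of trace zero. So Lemma \ref{average}(i),(ii) and \eqref{inter} give
\begin{align*}
2\gamma^2\ge\av{[X',h]}^2&=\frac2N\sum_j\tau\big(h^2(X_j')^2\big)-2\lge\Phi_{X',X'}h,h\rge\\
&\ge2(1-q_*-C\eps^2)\|h\|_2^2\ge(1-q_*)\|h\|_2^2.
\end{align*}
Thus $\|h\|_2\le C\gamma$. From the identity
\[
\lambda(uX'-Zu)=(aX'-Za)-uhX'+Zuh
\]
we conclude that $X''=uX'u^*$ satisfies $\av{X''-Z}\le C\gamma$.

\emph{Step 3: replacing $Z$ by a rotation of $X$.} Write $\Pi_1X''=GX$, where $G$ is a real contraction. Since $\Pi_1Z=Z$, we have $\av{X''-GX}\le\av{X''-Z}$. Let $G=O|G|$ with $O\in O(N)$, and let $\tr$ be the normalized trace. Then
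\[
\av{OX-GX}^2=\tr\big((1-|G|)^2\big)\le\tr(1-|G|^2)=\av{X''-GX}^2.
\]
Therefore $\eps=d(X,X')\le\av{X''-OX}\le C_0\gamma$, where $C_0\ge1$ depends only on $q_*$. In other words,
\[
1\le2C_0|q|^k+C_0C_k|q|^{-k}\eps.
\]
Choose the least $k\ge1$ with $|q|^k\le1/(4C_0)$. Then $k$ is bounded in terms of $q_*$, and $|q|^k\ge|q|/(4C_0)$. It follows that $|q|\le8C_0^2C_k\eps$. This is a contradiction if $C_*$ is large enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(i) For finite $n\le N$, let $Q_n$ be the upper left $n\times n$ corner of $Q$. We apply Proposition \ref{transport} to $Q_n$. At $t=0$, the only pairings which contribute to moments are those in which no $n$-chord is crossed. This means that $X_n$ is a standard semicircular variable, free from $X_1,\ldots,X_{n-1}$. We thus obtain a trace-preserving isomorphism from the reduced free product $\ax_{Q_{n-1}}*C^*(S_n)$ onto $\ax_{Q_n}$ which is the identity on $\ax_{Q_{n-1}}$. Here $\ax_{Q_0}=\cz$.

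By induction we get trace-preserving isomorphisms $C^*(S_1,\ldots,S_n)\to\ax_{Q_n}$, each extending the previous one. If $N=\infty$, we pass to the closure of the union. A trace-preserving isomorphism extends to the von Neumann algebras, so $\Ga_Q\cong L(\fz_N)$.

(ii) Suppose that $\Ga_q(\rz^N)*B\cong L(\fz_r)$ for some tracial von Neumann algebra $B$, possibly $B=\cz$. We have $L(\fz_r)*L(\fz_\infty)\cong L(\fz_\infty)$ by \cite{Dy94,Ra94}. After enlarging $B$, we may therefore identify $\Ga_q(\rz^N)*B$ with the free Gaussian algebra $\Ga_0(K)$ of an infinite-dimensional real Hilbert space $K$. Put
\[
\mx=\Ga_0(K\oplus K)=\mx_1*\mx_2,\qquad\mx_1=\Ga_0(K\oplus0),\quad\mx_2=\Ga_0(0\oplus K).
\]
The $q$-Gaussian generators $X$ lie in $\mx_1$, and $\mx=W^*(X)*(B*\mx_2)$. The decomposition of $L^2(\mx)$ into reduced words shows that $X$ is admissible.

Let $\alpha_t$ be the automorphism of $\mx$ induced by the rotation of $K\oplus K$ through the angle $t$. Each tuple $\alpha_t(X)$ is admissible. The function $t\mapsto d(X,\alpha_t(X))$ vanishes at $0$. It is continuous, because its values at $s$ and $t$ differ by at most $\av{\alpha_s(X)-\alpha_t(X)}$.

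The tuple $X'=\alpha_{\pi/2}(X)$ lies in $\mx_2$. As an $\mx_1$-$\mx_2$-bimodule, $L^2(\mx)$ is a multiple of $L^2(\mx_1)\otimes L^2(\mx_2)$. So Lemma \ref{average}(ii) gives $\|\Phi_{OX,X'}\|\le C\eps^2$ for every $O\in O(N)$. Hence, for every unitary $u\in\mx$,
\[
\av{uX'u^*-OX}^2=2-2\lge\Phi_{OX,X'}u,u\rge\ge2-C\eps^2.
\]
If $C_*$ is large, this gives $d(X,X')\ge1>\eps$. By continuity, $d(X,\alpha_t(X))=\eps$ for some $t$. This contradicts Proposition \ref{gap}.

Finally, $\ax_Q$ has a unique tracial state \cite{AJW26}. An isomorphism $\ax_Q\cong C^*(S_1,\ldots,S_n)$ would therefore preserve the vacuum traces. It would extend to an isomorphism $\Ga_q(\rz^N)\cong L(\fz_n)$, which we have just excluded.
\end{proof}

\end{document}
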